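\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oS}{\overline S}
\newcommand{\oM}{\overline M}
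\newcommand{\tY}{\widetilde Y}
\newcommand{\tV}{\widetilde V}
\newcommand{\tW}{\widetilde W}
\newcommand{\ws}{\mathrm{ws}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\vol}{vol}

\title[Geometric André--Oort with a linear bound]{Volumes of weakly special families:\\ geometric André--Oort with a linear bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
The weakly special subvarieties of positive dimension of a subvariety $V$ of a Shimura variety $S$ fill out finitely many weakly special products. This was proved by Ullmo using functional transcendence, and again by Richard and Ullmo using homogeneous dynamics. We show that the log canonical volumes of these products add up to at most $c\vol(V)$, where $c$ is effective and depends only on $\dim S$. The singularities of $V$ are arbitrary, and the linear dependence is optimal. The same inequality holds for all the families of weakly optimal subvarieties in the geometric Zilber--Pink theorem. It replaces the polynomial degree bounds of Binyamini and Daw by bounds with optimal exponents, uniform in $S$. The proof goes through a volume inequality for general algebraic foliations.
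\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The geometric part of André--Oort, quantitatively}

\subsubsection{Weakly special subvarieties}\label{types}
Let $\bG$ be an adjoint semisimple $\Q$-group without compact $\Q$-factor, whose symmetric space $X$ is Hermitian of dimension $n$. Let $\Gamma\subset\bG(\Q)\cap\bG(\R)^+$ be a neat arithmetic group, and let $\pi\colon X\to S=\Gamma\backslash X$ be the projection. We call $S$ an \emph{arithmetic variety}. Subvarieties are closed, algebraic and defined over $\CC$.

An irreducible subvariety of $S$ is \emph{weakly special} if it is totally geodesic. The analytic components of its preimage in $X$ are the \emph{weakly special subspaces}. A non-empty intersection of such subspaces is again one.

We recall their structure from \cite[\S\S3--4]{Mo} and \cite[\S3]{U}. Let $Z$ be a weakly special subspace and $x\in Z$. Let $\bH$ be the identity component of the Zariski closure of the stabiliser of $Z$ in $\Gamma$, and $\bN$ the identity component of the normaliser of $\bH$. Then $Z=\bH(\R)^+x$, and $\bN(\R)^+x$ is a totally geodesic product $X_1\times X_2$ of Hermitian domains in which $Z$ is a slice $X_1\times\{x_2\}$. We call $T=(\bH,X_1\times X_2)$ the \emph{type} of $Z$, and put $X_T=X_1\times X_2$.

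There are countably many types. The weakly special subspaces of type $T$ are exactly the slices $Z^T_y=X_1\times\{y_2\}$, for $y=(y_1,y_2)\in X_T$. The quotient $S_T$ of $X_T$ by the stabiliser of $T$ in $\Gamma$ comes with algebraic maps
\[
S\xleftarrow{\ \psi_T\ }S_T\xrightarrow{\ q_T\ }S_{T,2},
\]
where $\psi_T$ is finite and $S_{T,2}$ is the quotient of $X_2$ by a neat arithmetic group.

\begin{definition}
A \emph{weakly special product} is a subvariety $\psi_T(q_T^{-1}(V_2))$, where $\dim X_1>0$ and $V_2\subset S_{T,2}$ is irreducible. We allow $V_2$ to be a point. For $V\subset S$, we write $V^{\ws}$ for the union of the weakly special subvarieties of positive dimension contained in $V$.
\end{definition}

\subsubsection{Volume and degree}
Let $Y$ be an irreducible quasi-projective variety of dimension $k\geq1$. Write a resolution of $Y$ as $\tY\smallsetminus D_Y$, with $\tY$ smooth projective and $D_Y$ a simple normal crossing divisor. The \emph{log canonical volume}
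\[
\vol(Y)=\limsup_{u\to\infty}\ \frac{k!}{u^k}\,h^0\big(\tY,u(K_{\tY}+D_Y)\big)
\]
is invariant under proper birational maps. For a hyperbolic curve of genus $g$ with $s$ punctures it equals $2g-2+s$.

Let $L$ be the ample line bundle on the Baily--Borel compactification $S^*$ which extends $K_S$. Sections of its $\delta$-th power are \emph{modular forms of weight $\delta$}. If $Y$ is finite over $S$, we write $\deg Y$ for its degree with respect to the pull-back of $L$. This is a positive integer.

\subsubsection{Statement}
Ullmo \cite{U} deduced from the hyperbolic Ax--Lindemann theorem \cite{KUY} that $V^{\ws}$ is a finite union of weakly special products. Richard and Ullmo gave a proof by equidistribution and o-minimality \cite[Théorème 1.3]{RU}. Neither proof gives an estimate for the number or the size of these products. We prove the following.

\begin{theorem}\label{T1}
For every $n$ there is an effectively computable constant $c(n)$ with the following property. Let $S$ be an arithmetic variety of dimension $n$, and $V\subset S$ an irreducible subvariety of positive dimension. Then $V^{\ws}$ is Zariski closed, its irreducible components $W_1,\dots,W_s$ are weakly special products, and
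\[
\sum_{i=1}^s\vol(W_i)\leq c(n)\vol(V),\qquad s\leq\sum_{i=1}^s\deg W_i\leq c(n)\vol(V).
\]
\end{theorem}

The right-hand side depends neither on $\bG$, nor on $\Gamma$, nor on the embedding of $V$. Linear growth cannot be improved, even in a fixed $S$ and with $V^{\ws}\neq V$ (see \S\ref{sharp}).

\subsubsection{Earlier estimates}
Daw, Javanpeykar and Kühne \cite{DJK} bounded effectively the degrees of the non-factor maximal special subvarieties of $V$. The closest result to ours is that of Binyamini and Daw \cite[Theorems 4 and 5]{BD}. They bound the families of weakly optimal subvarieties, and their members, by a polynomial in $\deg V$ which depends on $S$. Related effective results for variations of Hodge structure are in \cite{PS,BU}.

A bound linear in a volume was obtained recently by Hu and Zhang \cite{HZ} for a different problem: counting the maximal complex totally geodesic submanifolds of a smooth non-arithmetic ball quotient.

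\subsection{Weakly optimal subvarieties and strategy}
Theorem \ref{T1} is the case of defect zero of a statement of Zilber--Pink type.

\begin{definition}
For an irreducible $C\subset S$, let $\langle C\rangle$ be the smallest weakly special subvariety containing $C$. The \emph{defect} of $C$ is $\dim\langle C\rangle-\dim C$. We say that $C\subset V$ is \emph{weakly optimal} in $V$ if every irreducible $C_1$ with $C\subsetneq C_1\subset V$ has strictly larger defect.
\end{definition}

Daw and Ren \cite[Proposition 6.3]{DR} showed that these subvarieties come in finitely many families.

\begin{theorem}\label{T2}
Let $S$ and $V$ be as in Theorem \ref{T1}. There are finitely many types $T_i$ and irreducible subvarieties $W_i\subset\psi_{T_i}^{-1}(V)$ of positive dimension with the following properties.
\begin{enumerate}
\item Every weakly optimal $C\subset V$ of positive dimension is the image of an irreducible component of a fibre of some $q_{T_i}|_{W_i}$. The corresponding fibre of $q_{T_i}$ has image $\langle C\rangle$, and $\deg C\leq\deg W_i$.
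\item For an effectively computable $c(n)$,
\[
\sum_i\big(\vol(W_i)+\deg W_i\big)\leq c(n)\vol(V).
\]
\end{enumerate}
\end{theorem}

In particular at most $c(n)\vol(V)$ groups $\bH$ occur, up to conjugation by $\Gamma$. In terms of degrees we obtain the following.

\begin{corollary}\label{Bez}
Let $k=\dim V$ and $1\leq j\leq k$. After enlarging $c(n)$,
\[
\sum_{\dim W_i=j}\deg W_i\leq c(n)\,(\deg V)^{k-j+1}.
\]
If $V$ is a component of the common zero locus of modular forms of weights at most $\delta$, where $\delta\geq1$, then also
\[
\sum_{\dim W_i=j}\deg W_i\leq c(n)\,\delta^{\,n-j}\deg S .
\]
Both bounds also apply to the degree of any weakly optimal subvariety of dimension $j$, and to the total degree of the $j$-dimensional components of $V^{\ws}$.
\end{corollary}

The two exponents are optimal for every $j$. The second bound has the shape of those of Amoroso--Viada \cite{AV} and Martínez \cite{Ma} for algebraic tori.

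The proof starts, as in \cite{BD}, from the Ax--Schanuel theorem \cite{MPT}. It identifies the families $W_i$ with components of the locus where a variety meets the leaves of a foliation in large dimension. Unless it is the whole variety, this locus lies in a Jacobian divisor, much as the lines on a non-ruled surface lie in Salmon's flecnode divisor. One then repeats the argument on each component of the divisor. A descent of this kind, through Gauss graphs in a fixed smooth variety, is used in \cite{HZ}.

The difficulty is that the components are very singular. The degree of the next divisor is governed by their canonical class, so an induction on degrees alone loses a power at each step. We carry an adjoint volume through the induction instead, and pass to a new canonical model at each step. Each step then costs only a constant factor.

Our results say nothing about isolated special points. We do not know whether the constant can be made to depend on $\dim V$ alone.

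\subsection{General foliations}\label{genfol}
The descent uses nothing about arithmetic groups. Let $\oM$ be a smooth projective variety of dimension $d$, let $M\subset\oM$ be a dense Zariski open subset, and let $\cF\subset T_M$ be an integrable algebraic subbundle. Line bundles are written additively, and pull-backs are usually omitted. Let $B$ be a line bundle on $\oM$ such that:
\begin{itemize}
\item[(H1)] $B$ is nef, and its global sections define a quasi-finite morphism from $M$ to a projective space;
\item[(H2)] the global sections of $\Omega^1_{\oM}(B)$ generate it over $M$, and those which vanish on $\cF$ generate the subbundle $\cF^\perp(B)$ over $M$.
\end{itemize}
Any sufficiently ample $B$ will do. Put $A=(d+2)B$.

Let $Y$ be irreducible and finite over $M$. A \emph{model} of $Y$ is a smooth projective variety $\tY$, birational to $Y$, on which the map to $\oM$ is a morphism. The number
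\[
v_A(Y)=\vol(K_{\tY}+A)
\]
does not depend on the model. For $Y\subset M$ and $e\geq1$, let $\Sigma_e(Y)$ be the set of $y\in Y$ at which $Y$ meets the local leaf through $y$ in dimension at least $e$.

\begin{theorem}\label{T3}
Let $Y\subset M$ be irreducible of dimension $k\geq1$. Then $\Sigma_e(Y)$ is Zariski closed, and its irreducible components $\cY_i$ satisfy
\[
\sum_i v_A(\cY_i)\leq 3^{k^2}v_A(Y).
\]
\end{theorem}

\subsection{Organisation of the text}
Section \ref{prelim} recalls facts on volumes and constructs adjoint sections. Section \ref{divisors} compares the volume of a variety with that of its divisors; this is the central estimate. Theorem \ref{T3} follows in Section \ref{foliations}. Section \ref{positivity} collects positivity statements on arithmetic varieties, with constants depending only on $n$. Section \ref{horizontal} relates weakly optimal subvarieties to a foliation. Section \ref{application} proves the remaining statements and their optimality.

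\section{Preliminaries}\label{prelim}

\subsection{Volumes and vanishing}
The volume of a $\Q$-divisor $N$ on a projective variety of dimension $k$ is $\limsup k!\,h^0(uN)/u^k$. It is continuous and homogeneous of degree $k$, and equals $N^k$ if $N$ is nef. It does not decrease when a pseudo-effective class is added, nor under generically finite pull-back \cite[\S2.2]{La}. By the ramification formula, a finite surjection $Y'\to Y$ gives
\begin{equation}\label{finite}
v_A(Y)\leq v_A(Y'),\qquad \vol(Y)\leq\vol(Y').
\end{equation}

We use Nadel's vanishing theorem in the following form \cite[Corollary 9.4.15]{La}. On a smooth projective variety, let $\mathfrak b$ be a non-zero ideal and $N_0,N$ line bundles. Suppose that $\mathfrak b(N_0)$ is globally generated and that $N-aN_0$ is nef and big. Then
\begin{equation}\label{nadel}
H^1\big(\cO(K+N)\otimes\cJ(\mathfrak b^a)\big)=0,
\end{equation}
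where $\cJ$ denotes the multiplier ideal. If $\mathfrak b$ is the ideal of a smooth subvariety of codimension $s$ and $a\geq s$ is an integer, then $\cJ(\mathfrak b^a)=\mathfrak b^{a-s+1}$.

\subsection{Adjoint sections}
Here and in Section \ref{divisors} we keep the notation of \S\ref{genfol} and assume only (H1). Let $Y$ be irreducible of dimension $k\geq1$ and finite over $M$, with normalisation $Y^\nu$. The part of a model $\tY$ lying over $M$ maps properly and birationally to $Y^\nu$. So every prime divisor of $Y^\nu$ appears on $\tY$. The bundle $B$ is nef and big on $\tY$.

\begin{lemma}\label{adjoint}
\begin{enumerate}
\item There is a non-zero section $\sigma_0$ of $K_{\tY}+(k+1)B$ whose divisor on $Y^\nu$ contains the singular locus of $Y^\nu$. In particular $K_{\tY}+A$ is big.
\item Let $F$ be a prime divisor of $Y^\nu$. Then $F$ is not in the base locus of $|K_{\tY}+A|$, and this linear system is generically finite on $F$.
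\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (H1) and a general linear projection, there are sections $f_0,\dots,f_k$ of $B$ defining a quasi-finite dominant morphism $Y^\nu\to\PP^k$. Put
\[
\sigma_0=\sum_i(-1)^if_i\,df_0\wedge\dots\wedge\widehat{df_i}\wedge\dots\wedge df_k .
\]
This is a global section of $K_{\tY}+(k+1)B$. On the smooth locus of $Y^\nu$ it vanishes exactly where the morphism is not étale. By the Zariski--Nagata purity theorem, the non-étale locus in $Y^\nu$ has pure codimension one. It is therefore the support of the divisor of $\sigma_0$, and it contains every singular point.

(2) Let $y$ be a general point of $F$, and let $\mathfrak b$ be the ideal on $\tY$ generated by the sections of $B$ vanishing at $y$. By (H1), $y$ is an isolated zero of $\mathfrak b$. It is then an isolated zero of $\cJ(\mathfrak b^k)\subset\cJ(\mathfrak m_y^k)=\mathfrak m_y$. By \eqref{nadel}, some section of $K_{\tY}+(k+1)B$ is non-zero at $y$. Now multiply it by the sections of $(d+1-k)B$.
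\end{proof}

\section{Volumes of divisors and canonical models}\label{divisors}

Comparing the volumes of a variety and of its subvarieties by adjunction is familiar from the study of pluricanonical maps \cite{HM,Ta}. We need a version which sums over all the components of a divisor, whatever their singularities.

\begin{proposition}\label{key}
Suppose $k\geq2$. Let $\sigma$ be a non-zero section of $2(K_{\tY}+A)$, and let $F_1,\dots,F_s$ be the prime divisors of $Y^\nu$ along which it vanishes. Then
\[
\sum_i v_A(F_i)\leq 3^k\,v_A(Y).
\]
\end{proposition}

\begin{proof}
Let $H$ be a small ample effective $\Q$-divisor on $\tY$. The class $A+H$ is ample, so it contains a klt boundary, and $K_{\tY}+A+H$ is big. By \cite[Theorem 1.2]{BCHM} it has a log canonical model $Y'$. Thus $Y'$ is normal and projective, and there is a smooth $Y''$ with birational morphisms $\mu\colon Y''\to\tY$ and $q\colon Y''\to Y'$ such that
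\begin{equation}\label{zariski}
K_{Y''}+\mu^*(A+H)\sim_\Q q^*P+N .
\end{equation}
Here $P$ is ample, $N$ is effective and $q$-exceptional, and $P^k=\vol(K_{\tY}+A+H)$. We may assume that the strict transforms of the $F_i$ on $Y''$ are smooth. We still denote them by $F_i$.

All sections of sufficiently divisible multiples of \eqref{zariski} come from $Y'$. By Lemma \ref{adjoint}(2), $q$ therefore contracts no $F_i$. Put $G=q^*q_*(\operatorname{div}\sigma+2\mu^*H)$. This divisor is effective and $G\sim_\Q2q^*P$. The coefficient $m_i$ of $F_i$ in $G$ is at least $1$. Hence
\begin{equation}\label{sumdeg}
\sum_iP^{k-1}\cdot q(F_i)\leq2P^k .
\end{equation}

Fix $i$, and put $R=G/m_i-F_i-N$. The support of $R$ does not contain $F_i$, and $q_*R$ is effective. As $\mu^*(A+H)$ is semiample, we can choose an effective $\Delta\sim_\Q\mu^*(A+H)$, not containing $F_i$, such that $\Delta|_{F_i}$ and $R|_{F_i}$ have no common component. By \eqref{zariski},
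\begin{equation}\label{crepant}
K_{Y''}+F_i+R+\Delta\sim_\Q(1+2/m_i)\,q^*P .
\end{equation}

Let $F_i'$ be the normalisation of $q(F_i)$, and $g\colon F_i\to F_i'$ the induced birational morphism. By \eqref{crepant}, $g_*\big((R+\Delta)|_{F_i}\big)$ is the different on $F'_i$ of the effective divisor $q_*(R+\Delta)$. The different of an effective divisor on a normal variety is effective, with no assumption on the singularities \cite[\S4.1]{K2}. By the choice of $\Delta$, the divisor $g_*(R|_{F_i})$ is then effective. Restricting \eqref{crepant} to $F_i$ gives
\[
g_*\big(K_{F_i}+\Delta|_{F_i}\big)\sim_\Q(1+2/m_i)\,P|_{F_i'}-g_*(R|_{F_i}).
\]
Sections inject under birational push-forward, so
\[
v_A(F_i)\leq\vol\big(K_{F_i}+\Delta|_{F_i}\big)\leq3^{k-1}\,P^{k-1}\cdot q(F_i).
\]
Sum over $i$, apply \eqref{sumdeg}, and let $H$ tend to $0$.
\end{proof}

\section{Foliations and volumes in a general setting}\label{foliations}

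\begin{proof}[Proof of Theorem \ref{T3}]
We argue by induction on $k$. We may assume that $k\geq e$ and $\Sigma_e(Y)\neq Y$.

Locally on $M$, the leaves are the fibres of a submersion. Fibre dimension is upper semicontinuous, so $\Sigma_e(Y)$ is closed in the usual topology. If $T_yY\cap\cF_y$ had dimension at least $e$ at a general point $y$, the constant rank theorem would make $\Sigma_e(Y)$ dense, hence equal to $Y$. So the image of $\cF^\perp$ in $\Omega^1_Y$ has generic rank at least $u=k-e+1$.

By (H2) there are sections $\alpha_1,\dots,\alpha_k$ of $\Omega^1_{\oM}(B)$ such that $\alpha_1,\dots,\alpha_u$ vanish on $\cF$ and
\[
\sigma_1=\alpha_1\wedge\dots\wedge\alpha_k\in H^0(\tY,K_{\tY}+kB)
\]
is non-zero. Take $\sigma_0$ from Lemma \ref{adjoint}. Multiplying $\sigma_0\sigma_1$ by a section of $(2d+3-2k)B$ gives a non-zero section $\sigma$ of $2(K_{\tY}+A)$. Let $F_i$ be the components of its divisor on $Y^\nu$, and let $Y_i\subset Y$ be their images.

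Outside the $F_i$, the variety $Y^\nu$ is smooth and $\alpha_1,\dots,\alpha_u$ are linearly independent. There the map from $Y^\nu$ to the local leaf space has rank at least $u$, so its fibres have dimension at most $e-1$.

Now let $U\subset Y$ be an irreducible analytic germ of dimension at least $e$ contained in a leaf. It is the image of an irreducible germ of the same dimension in $Y^\nu$. By the last paragraph, that germ lies in some $F_i$. Therefore
\[
\Sigma_e(Y)=\bigcup_i\Sigma_e(Y_i).
\]
If $k=1$ this set is empty. If $k\geq2$, Proposition \ref{key} and \eqref{finite} give $\sum v_A(Y_i)\leq3^kv_A(Y)$. The induction hypothesis finishes the proof, because $k+(k-1)^2\leq k^2$.
\end{proof}

\section{Uniform positivity on arithmetic varieties}\label{positivity}

From now on, $c$ denotes an effectively computable positive integer depending only on $n$. Its value may change at each occurrence.

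\subsection{Compactifications}
Let $\oS$ be a smooth projective toroidal compactification of $S$ with simple normal crossing boundary $D$. The pull-back of $L$ to $\oS$ is $K_{\oS}+D$ \cite[Proposition 3.4]{Mu}.

\begin{lemma}\label{veryample}
There is an effectively computable $m_0=m_0(n)$ such that $m_0L$ is very ample on $S^*$.
\end{lemma}

\begin{proof}
The variety $S^*$, with the push-forward of $D$, is a log canonical pair whose log canonical class is the ample Cartier class $L$. Fujino's effective base point free theorem \cite[Theorem 1.1]{F1} gives an explicit $a=a(n)\geq2$ such that $aL$ is globally generated. Kodaira vanishing for log canonical pairs \cite[Theorem 8.1]{F2} gives $H^i(S^*,uL)=0$ for $i>0$ and $u\geq2$. So $(n+1)aL$ is $0$-regular with respect to $aL$, and $(n+2)aL$ is very ample \cite[Example 1.8.22]{La}.
\end{proof}

\subsection{The adjoint flat bundle}\label{flat}
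Let $\mathfrak g$ be the complexified Lie algebra of $\operatorname{Aut}(X)$, so that $\dim\mathfrak g\leq n^2+2n$. In the Harish-Chandra realisation $X\subset\CC^n$, it is a Lie algebra of polynomial vector fields. It contains the $\partial_i=\partial/\partial z_i$ and the Euler field $\sum z_i\partial_i$.

The flat bundle $\Gamma\backslash(X\times\mathfrak g)$ is a direct factor of the polarised variation of Hodge structure defined by $\operatorname{Lie}\bG$. The other factor has type $(0,0)$, and the local monodromy around $D$ is unipotent. Let $\cG$ be the canonical extension of this flat bundle to $\oS$. It has a logarithmic connection, is self-dual, and has trivial determinant. By \cite[\S3]{Mu} and \cite[\S4]{Ha}, its Hodge graded pieces are
\[
\Omega=\Omega^1_{\oS}(\log D),\qquad\text{a direct summand of }\Omega\otimes\Omega^\vee,\qquad\Omega^\vee .
\]
The quotient map $\cG\to\Omega^\vee$ is evaluation of vector fields.

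The bundle $\Omega$ is the smallest step of the Hodge filtration, so it is nef by the semipositivity theorem \cite[Theorem 17]{Ka}. Nefness passes to tensor products, quotients and extensions \cite[Theorem 6.2.12]{La}. Since $\Omega^\vee(L)=\bigwedge^{n-1}\Omega$, it follows that $\cG(L)$ is nef.

\subsection{Generation by sections}
We write $\PP(\cE)$ for the bundle of lines in $\cE$, and $\xi$ for $\cO(1)$. If $\cE$ has rank $r$, the relative canonical class is $-r\xi-\det\cE$.

\begin{lemma}\label{jets}
Let $\cE$ be a vector bundle of rank $r$ on $\oS$, with trivial determinant, such that $\cE^\vee(nL)$ is nef. Let
\[
t\geq t_0:=(r+1)n+(n+1)m_0+2 .
\]
Then the global sections of $\cE^\vee(tL-D)$ surject onto its $1$-jets at every $x\in S$.
\end{lemma}

\begin{proof}
Let $\mathfrak b$ be the ideal of the fibre of $\PP(\cE)$ over $x$. By Lemma \ref{veryample}, $\mathfrak b(m_0L)$ is globally generated. Also $\cJ(\mathfrak b^{n+1})=\mathfrak b^2$. We have
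\[
\xi+tL-D=K_{\PP(\cE)}+(n+1)m_0L+\big[(r+1)(\xi+nL)+(t-t_0+1)L\big].
\]
The class in brackets is nef. It is big because $(\xi+nL)^{r-1}L^n>0$. By \eqref{nadel}, the sections of $\xi+tL-D$ surject onto its sections modulo $\mathfrak b^2$, which is the assertion.
\end{proof}

\subsection{Comparison of volumes}
For $Y$ irreducible and finite over $S$, and an integer $\delta\geq0$, put
\[
v_\delta(Y)=\vol(K_{\tY}+\delta L).
\]
This is non-decreasing in $\delta$. Part (3) of the next lemma follows from Brunebarbe's higher-dimensional Arakelov inequality \cite{Br}. We include the argument in order to control the constant.

\begin{lemma}\label{compare}
Let $j=\dim Y\geq1$. Then:
\begin{enumerate}
\item $\vol(Y)\leq v_c(Y)$;
\item $\delta^j\deg Y\leq v_{\delta+c}(Y)$;
\item $v_\delta(Y)\leq(1+c\delta)^j\vol(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a model $\tY\to\oS$ on which the reduced preimage $D_Y$ of $D$ has simple normal crossings. Lemma \ref{jets} for $\cE=\cO$ shows that $cL-D_Y$ is effective, which gives (1). Lemma \ref{adjoint}(1) for $B=m_0L$ shows that $K_{\tY}+(j+1)m_0L$ is effective, which gives (2).

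For (3), put $\Omega_Y=\Omega^1_{\tY}(\log D_Y)$ and $\kappa=K_{\tY}+D_Y$. It is enough to show that $c\kappa-L$ is pseudo-effective on one model. The nef bundle $\bigwedge^j\Omega$ has a non-zero map to $\kappa$, so $\kappa$ is pseudo-effective. By Campana--P\u aun \cite[Theorem 1.3]{CP}, every quotient of a tensor power of $\Omega_Y$ then has pseudo-effective determinant.

Pull back to $\tY$ the graded Higgs bundle of $\bigwedge^n\cG$. Its first piece is $L$. For $0\leq i\leq2n$, let $\cI_i$ be the image of $L\otimes(\Omega_Y^\vee)^{\otimes i}$ under the iterated Higgs field, and let $g_i$ be its rank. Then $\cI_i^\vee(L)$ embeds in $\Omega_Y^{\otimes i}$, so
\begin{equation}\label{psef}
i\,j^{\,i-1}\kappa-g_iL+c_1(\cI_i)\quad\text{is pseudo-effective.}
\end{equation}
Choose the model so that the saturation of $\bigoplus\cI_i$ is a subbundle. It is stable under the Higgs field. By Simpson's semistability theorem \cite{Si}, it has degree at most $0$ on every curve not contained in $D_Y$. Hence $-\sum c_1(\cI_i)$ is pseudo-effective \cite{BDPP}. Add this class to the sum of the classes \eqref{psef}. Since $g_0=1$ and $L$ is nef, the claim follows.
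\end{proof}

\section{Weakly optimal subvarieties and the horizontal foliation}\label{horizontal}

Fix an irreducible $V\subset S$ of dimension $k$, and put $V_X=\pi^{-1}(V)$. In this section we also fix integers $1\leq e\leq m<n$. We study the weakly optimal $C\subset V$ with $\dim C=e$ and $\dim\langle C\rangle=m$. The construction is a variant of that of \cite{BD}, with a projective space in place of a Chow variety.

\subsection{The foliation}
Put $E=(\bigwedge^n\mathfrak g)^{\oplus(n-m)}$. An element $\varphi\in E$ gives $n-m$ anticanonical sections on $X$, with polynomial coefficients. We say that $\varphi$ is \emph{regular} at a common zero $y$ of these sections if their differentials at $y$ are independent. The zero locus is then smooth of dimension $m$ at $y$.

\begin{lemma}\label{linear}
Let $Z$ be a weakly special subspace of dimension $m$, and $y\in Z$. Some $\varphi\in E$ vanishes on $Z$ and is regular at $y$.
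\end{lemma}

\begin{proof}
We use only that $Z$ is complex and totally geodesic, so we may move $y$ to $0$. The rotations $z\mapsto e^{i\theta}z$ are isometries preserving $T_0Z$, so they preserve $Z$. Hence $Z$ is the intersection of $X$ with a linear subspace. Wedging the Euler field with $n-1$ of the $\partial_i$ gives $\pm z_a\,\partial_1\wedge\dots\wedge\partial_n$ for each $a$. So all linear equations come from $\bigwedge^n\mathfrak g$.
\end{proof}

Put $\cE=(\bigwedge^n\cG)^{\oplus(n-m)}$. Its rank $r$ is at most $c$, and it satisfies the hypotheses of Lemma \ref{jets} by \S\ref{flat}. Put
\[
\oM=\PP(\cE),\qquad M=\Gamma\backslash(X\times\PP(E)).
\]
Let $\cF$ be the foliation of $M$ by the images of the sets $X\times\{[\varphi]\}$. Given an integer $\delta\geq0$, set
\[
t=t_0+\delta,\qquad B=2(\xi+tL),\qquad A=(\dim M+2)B=b(\xi+tL),
\]
where $b=2(n+r+1)$.

\begin{lemma}
The bundle $B$ satisfies \textup{(H1)} and \textup{(H2)}.
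\end{lemma}

\begin{proof}
The class $\xi+tL$ is nef. By Lemma \ref{jets} its sections surject onto $1$-jets at every point of $M$. This gives (H1). It also shows that the forms $f\,dg-g\,df$, for sections $f,g$ of $\xi+tL$, generate $\Omega^1_M(B)$.

The logarithmic connection embeds $\Omega^1_{\oM/\oS}$ in $\Omega^1_{\oM}(\log D)$, with image $\cF^\perp$ over $M$. The bundle $\Omega^1_{\oM/\oS}(2\xi)$ is a quotient of $\bigwedge^2\cE^\vee$. By Lemma \ref{jets}, $\Omega^1_{\oM/\oS}(B-2D)$ is thus generated over $M$ by global sections. These sections vanish on $D$, so they are regular sections of $\Omega^1_{\oM}(B)$.
\end{proof}

\subsection{The incidence variety}
Let $\cE'$ be the kernel of the surjective evaluation map $\cE\to\cO(-L)^{\oplus(n-m)}$, and let $r'$ be its rank. Then $\det\cE'=(n-m)L$. Put
\[
J=\PP(\cE'|_V)\subset M .
\]
This variety is irreducible. Its preimage in $X\times\PP(E)$ consists of the pairs $(y,[\varphi])$ with $y\in V_X$ and $\varphi(y)=0$.

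\begin{lemma}\label{upper}
We have $v_A(J)\leq c\,v_{c(\delta+1)}(V)$.
\end{lemma}

\begin{proof}
We use the model $\PP(\cE'|_{\tV})$. On it, with $a=b-r'>0$,
\[
K+A=K_{\tV}+a\xi+(bt-n+m)L .
\]
The bundle $\cE'^\vee(tL)$ is a quotient of $\cE^\vee(tL)$, so it is generated over $S$ by global sections. The same holds for its $(r'-1)$-th exterior power, which is $\cE'(wL)$ with $w=(r'-1)t-n+m$. Choosing $r'$ general sections of the latter gives an injection $\cE'^\vee\to\cO(wL)^{\oplus r'}$ on $\tV$. Taking symmetric powers,
\[
h^0\big(u(K+A)\big)\leq\binom{ua+r'-1}{r'-1}\,h^0\big(\tV,u(K_{\tV}+(bt-n+m+aw)L)\big).
\]
Let $u\to\infty$, and note that $bt+aw\leq c(\delta+1)$.
\end{proof}

\subsection{Families as components}
Fix a representative of each $\Gamma$-conjugacy class of types. Let $T$ be one of them, with slices of dimension $m$. For $y\in X_T$, consider the space of those $\varphi\in E$ which vanish on $Z^T_y$. Its dimension is constant, because $\bN(\R)^+$ acts transitively on $X_T$. These spaces therefore define a holomorphic projective subbundle
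\[
\cP_T\subset S_T\times_SM
\]
over $S_T$. Let $\cP_T^\circ$ be the open subset where $\varphi$ is regular at $y$. It meets every fibre, by Lemma \ref{linear}.

At a point of $\cP_T^\circ$, the germ of $Z^T_y$ at $y$ is the germ of the zero locus of $\varphi$. So $(y,[\varphi])$ determines $Z_y^T$, and hence $T$. It follows that
\begin{equation}\label{inj}
\coprod\nolimits_T\cP_T^\circ\longrightarrow M\quad\text{is injective.}
\end{equation}

Let $V_T(e)$ be the Zariski closed set of points of $\psi_T^{-1}(V)$ at which the restriction of $q_T$ to $\psi_T^{-1}(V)$ has fibre dimension at least $e$. The image of $\cP_T|_{V_T(e)}$ in $M$ is contained in $\Sigma_e(J)$.

Let $C$ be weakly optimal, with $\dim C=e$ and $\dim\langle C\rangle=m$. Let $Z$ be the smallest weakly special subspace containing a given local branch of $\pi^{-1}(C)$. Then $\pi(Z)=\langle C\rangle$. After translating by $\Gamma$, the type $T$ of $Z$ is one of our representatives. The branch determines an irreducible $C'\subset S_T$ above $C$, lying in a fibre of $q_T$. By optimality, $C'$ is a component of the intersection of that fibre with $\psi_T^{-1}(V)$.

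Let $W$ be a component of $V_T(e)$ containing $C'$. We call the pairs $(T,W)$ obtained in this way the \emph{optimal families} for $(e,m)$. The general fibre of $q_T|_W$ has dimension exactly $e$. Indeed, the fibre dimension is $e$ at a general point of $C'$. It is at least $e$ at any point of $W$ lying on no other component of $V_T(e)$.

We use the Ax--Schanuel theorem in the following form. Zariski closures of subsets of $X$ are taken in $\CC^n$.

\begin{theorem}[Mok--Pila--Tsimerman]\label{AS}
Let $U\subset V_X$ be an irreducible analytic germ at $y$, and let $Z_U$ be the smallest weakly special subspace containing it. Then
\[
\dim U^{\Zar}+\dim_y(V_X\cap Z_U)\geq\dim U+\dim Z_U .
\]
\end{theorem}

This is \cite[Theorem 1.1]{MPT} applied to an arithmetic quotient of $Z_U$. The Zariski closure of the image of $U$ in that quotient is irreducible and maps into $V$, so its dimension is at most $\dim_y(V_X\cap Z_U)$.

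\begin{proposition}\label{component}
Let $(T,W)$ be an optimal family. The image $\cY$ of $\cP_T|_W$ in $M$ is an irreducible component of $\Sigma_e(J)$. Distinct optimal families give distinct components.
\end{proposition}

\begin{proof}
The second assertion follows from \eqref{inj}. For the first we work in $X\times\PP(E)$, and write $\Sigma$ for the preimage of $\Sigma_e(J)$. It is analytic by Theorem \ref{T3}.

Choose $x\in Z$ above a general point of $C'$. The germ $U_0$ of $V_X\cap Z$ at $x$ is then smooth of dimension $e$, and $Z_{U_0}=Z$. Choose $\varphi_0$ vanishing on $Z$ and regular at $x$, and put $p=(x,[\varphi_0])$. We shall show that near $p$ the set $\Sigma$ is contained in the lift of $\cP_T|_{V_T(e)}$ to $X_T\times\PP(E)$, and hence equal to it. This suffices, since the irreducible closed analytic set $\cY$ then contains a non-empty open subset of $\Sigma_e(J)$.

\emph{Step 1: a general type along a component.}
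Choose a neighbourhood of $p$ in which, at each point $(y,[\varphi])$ above $J$, the element $\varphi$ is regular at $y$ and $J$ meets the leaf in dimension at most $e$. Let $\cY_0$ be an irreducible component of $\Sigma$ in this neighbourhood which passes through $p$.

At a point of $\cY_0$ lying on no other component, the fibre of $\cY_0\to\PP(E)$ has dimension $e$. By semicontinuity, all its fibres have pure dimension $e$. In particular $\cY_0$ contains $U_0\times\{[\varphi_0]\}$.

For each $z=(y,[\varphi])\in\cY_0$, choose an irreducible component $U_z\subset X$ of the germ of the fibre at $z$. It has dimension $e$. As $\varphi$ is regular at $y$, we have $\dim U_z^{\Zar}\leq m$.

There are countably many types. By Baire's theorem there is a type $T'$, not necessarily a representative, such that
\[
\Theta=\{z\in\cY_0:\ Z_{U_z}\text{ has type }T'\}
\]
lies in no proper closed analytic subset of $\cY_0$. Let $m'$ be the dimension of the slices of $T'$. The following hold for $z=(y,[\varphi])\in\Theta$, the last by Theorem \ref{AS}:
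\begin{itemize}
\item[(a)] $y\in X_{T'}$;
\item[(b)] the map $(y,[\varphi])\mapsto(y_2,[\varphi])$ on $\cY_0$ has fibre dimension at least $e$ at $z$;
\item[(c)] $\dim_y(V_X\cap Z^{T'}_y)\geq m'-m+e$.
\end{itemize}
Condition (a) is analytic, so it holds on all of $\cY_0$, and the map in (b) is defined. Conditions (b) and (c) are closed and analytic by the Cartan--Remmert theorem on fibre dimensions. So they too hold on all of $\cY_0$.

\emph{Step 2: $T'=T$.}
Condition (b) at $p$ gives $U_0\subset Z_x^{T'}$, hence $Z\subset Z^{T'}_x$. Now apply (c) at the points of $U_0\times\{[\varphi_0]\}$. As $\pi(U_0)$ is Zariski dense in $C$, we find that $C$ lies in a component $C_1$ of $V\cap\pi(Z_x^{T'})$ of dimension at least $m'-m+e$. The defect of $C_1$ is at most $m-e$, so $C_1=C$ by optimality. Thus $m'\leq m$. It follows that $Z_x^{T'}=Z$ and $T'=T$.

\emph{Step 3: $\varphi$ vanishes on the slice.}
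The condition $\dim_y(V_X\cap Z_y^T)>e$ defines a closed analytic subset of $\cY_0$ which does not contain $p$. For $z\in\Theta$ outside this subset, Theorem \ref{AS} gives $\dim U_z^{\Zar}\geq m$. Then $U_z$ is Zariski dense in $Z^T_y$, so $\varphi$ vanishes on $Z_y^T$. This last condition is analytic, and therefore holds on all of $\cY_0$. Together with (c), it says that $\cY_0$ lies in the lift of $\cP_T|_{V_T(e)}$.
\end{proof}

\begin{lemma}\label{lower}
In Proposition \ref{component} we have $v_\delta(W)\leq v_A(\cY)$.
\end{lemma}

\begin{proof}
The set $\cP_T|_W$ is an analytic component of the preimage of $\cY$ under the finite map $S_T\times_SM\to M$, so it is algebraic. By \eqref{inj} it is birational to $\cY$. Hence $\cY$ has a model $\PP(\cE'')$, where $\cE''$ is a subbundle of the pull-back of $\cE$ to a suitable model $\tW$. Let $s\leq r$ be its rank. On this model,
\[
K+A=(K_{\tW}+\delta L)+(\xi+t_0L)+(b-s-1)(\xi+tL)+\det\big(\cE''^\vee(tL)\big).
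\]
The last two terms are nef, so dropping them does not increase the volume. By Lemma \ref{jets} there is an injection $\cO^{\oplus s}\to\cE''^\vee(t_0L)$. So $u$ times the sum of the first two terms has at least
\[
\binom{u+s-1}{s-1}\,h^0\big(\tW,u(K_{\tW}+\delta L)\big)
\]
independent sections. Let $u\to\infty$.
\end{proof}

\subsection{The members of a family}

\begin{lemma}\label{member}
With $C$ and $W$ as above, $\deg C\leq\deg W$.
\end{lemma}

\begin{proof}
If $q_T(W)$ is a point, then $C'=W$. Assume it is not. Let $\omega$ and $\omega_2$ be the Chern forms of the invariant metrics on the canonical bundles of $S$ and $S_{T,2}$. Degrees of subvarieties are the integrals of powers of these forms \cite[Theorem 5.20]{K1}.

The cotangent bundle of $X$ is Griffiths semipositive. Along $X_T$ it has the cotangent bundle of $X_2$ as an orthogonal holomorphic summand. Therefore $\psi_T^*\omega\geq q_T^*\omega_2$. Let $h$ be the degree of a general fibre of $q_T|_W$. By Fubini's theorem,
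\[
\deg W\geq\int_W\psi_T^*\omega^e\wedge q_T^*\omega_2^{\dim W-e}=h\cdot\deg\overline{q_T(W)}\geq h .
\]
The last degree is taken in $S_{T,2}$, where it is a positive integer by neatness.

Take an irreducible curve in $W$ through a general point of $C'$ and a general point of $W$. Pull back the family $q_T|_W$ to the normalisation of this curve, and take an irreducible component containing the tautological section. Its fibres have pure dimension $e$, and one of them contains $C'$. Its projective closure is flat over the curve, so $\deg C\leq\deg C'\leq h$.
\end{proof}

\section{Application: the geometric parts of André--Oort and Zilber--Pink}\label{application}

\subsection{Proof of Theorem \ref{T2}}
Let the $(T_i,W_i)$ be the optimal families for all pairs $1\leq e\leq m<n$. A weakly optimal $C$ with $\langle C\rangle=S$ equals $V$. If this occurs, we add the pair formed by the type of $X$ and by $V$. Assertion (1) holds by construction and Lemma \ref{member}.

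For each $(e,m)$, apply Theorem \ref{T3} to $J$. By Proposition \ref{component} there are finitely many families. Lemmas \ref{lower} and \ref{upper} then give
\begin{equation}\label{master}
\sum_iv_\delta(W_i)\leq c\,v_{c(\delta+1)}(V)\qquad\text{for every integer }\delta\geq0 .
\end{equation}
Take for $\delta$ a large enough constant $c$. By Lemma \ref{compare}(1) and (2), the left-hand side bounds both $\sum\vol(W_i)$ and $\sum\deg W_i$. By Lemma \ref{compare}(3), the right-hand side is at most $c\vol(V)$.\qed

\subsection{Proof of Theorem \ref{T1}}
A maximal weakly special subvariety of $V$ is weakly optimal of defect zero. So we keep only the families with $e=m$. For these, $V_T(e)$ is a union of whole fibres of $q_T$. The map $q_T$ is smooth with connected fibres, so $W=q_T^{-1}(V_2)$ with $V_2$ irreducible.

Thus $\psi_T(W)$ is a weakly special product contained in $V^{\ws}$, and these finitely many products cover $V^{\ws}$. The components of $V^{\ws}$ are among them. The bounds follow from Theorem \ref{T2}, from \eqref{finite}, and from $\deg\psi_T(W)\leq\deg W$.\qed

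\subsection{Proof of Corollary \ref{Bez}}
For $\delta\geq1$, Lemma \ref{compare}(2) and \eqref{master} give
\begin{equation}\label{weighted}
\sum_i\delta^{\dim W_i}\deg W_i\leq c\,v_{c\delta}(V).
\end{equation}

Embed $S^*$ by $m_0L$. A general projection maps the closure of $V$ finitely and birationally onto a hypersurface of degree $h=m_0^k\deg V$ in $\PP^{k+1}$. On the normalisation, the canonical class is $(h-k-2)m_0L$ minus the conductor, which is effective. Hence
\[
v_u(V)\leq(m_0h+u)^k\deg V\qquad(u\geq0).
\]
Taking $\delta=\deg V$ in \eqref{weighted} proves the first bound.

For the second, apply Sections \ref{prelim} and \ref{divisors} with $\oM=\oS$, $M=S$ and $B=uL$. Here $u=c\delta$ is a multiple of $m_0$ which is at least $m_0\delta$, and at least the index on the right of \eqref{weighted}. Raise the given forms to the power $m_0$ and multiply them by all sections of suitable multiples of $m_0L$. This makes $V$ a component of the zero locus of sections of $B$.

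There is then a chain $S=Y_0\supset\dots\supset Y_{n-k}=V$, in which $Y_{a+1}$ is a component of the divisor on $Y_a$ of a section $f_a$ of $B$. Apply Proposition \ref{key} on $Y_a$ to the product of $f_a\sigma_0^2$ with a section of a suitable multiple of $B$. This gives $v_A(Y_{a+1})\leq3^nv_A(Y_a)$. So
\[
v_u(V)\leq v_A(V)\leq3^{n^2}v_A(S)\leq3^{n^2}\big((n+2)u+1\big)^n\deg S ,
\]
and \eqref{weighted} gives the second bound.

A weakly optimal $C$ of dimension $j$ has $\deg C\leq\deg W_i$ for some $W_i$ of dimension at least $j$, and both bounds are non-increasing in $j$. Finally, the components of $V^{\ws}$ are images of some of the $W_i$ under finite maps.\qed

\subsection{Optimality}\label{sharp}

\subsubsection{The exponents}
We use hypersurfaces, for which $k-j+1=n-j$. The case $j=k$ is shown by products $S_1\times V_2$. Let $1\leq j<k$, and put $s=n-j\geq2$. On $Y(1)^n=\CC^s\times\CC^j$, with coordinates $(x,y)$, consider
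\[
V_\delta:\qquad\sum_{a=1}^s(x_a^\delta-1)(y_1+\dots+y_j)^{a-1}=0 .
\]
The equation is monic in $x_1$ and specialises to $x_1^\delta+x_2^\delta-2$, so it is irreducible. Let $\mu_\delta$ be the group of $\delta$-th roots of unity. The hypersurface contains the $\delta^{n-j}$ weakly special subvarieties $F_\zeta=\{\zeta\}\times\CC^j$, for $\zeta\in\mu_\delta^s$. We claim that each is a component of $V_\delta^{\ws}$.

Otherwise $F_\zeta$ lies in a larger weakly special product $W\subset V_\delta$. In $Y(1)^n$ such a product splits as $Z\times W'$. Here $Z$ is a weakly special curve in a non-empty set $I$ of the coordinates, none of which is constant on $Z$, and $W'$ is a subvariety in the other coordinates.

If $I$ contains some $y_l$, then $I=\{y_l\}$, because $F_\zeta\subset W$. If not, $W$ contains the product of $Z$, a point and $\CC^j$. In both cases $W$ contains a line parallel to a $y_l$-axis on which $x\notin\mu_\delta^s$. The equation of $V_\delta$ does not vanish identically on such a line. This proves the claim.

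Now pass to a fixed neat Galois level, and take a component of the preimage of $V_\delta$. Its degree is $O(\delta)$, and it is a component of the divisor of a form of weight $O(\delta)$. Its weakly special locus has at least $\delta^{n-j}$ components of dimension $j$. So neither exponent in Corollary \ref{Bez} can be lowered.

\subsubsection{Linearity}
Fix $V_0\subset S_1$ with $\emptyset\neq V_0^{\ws}\neq V_0$, for instance one of the examples above. Let $C$ be a curve in a second arithmetic variety $S_2$, and suppose that $C$ is not weakly special. Projections of weakly special subvarieties are weakly special, so $V=V_0\times C$ has $V^{\ws}=V_0^{\ws}\times C$. Moreover
\[
\vol(Y\times C)=(\dim Y+1)\vol(Y)\vol(C).
\]
The ratio $\sum\vol(W_i)/\vol(V)$ in Theorem \ref{T1} is therefore positive and independent of $C$. By Lemma \ref{compare}, $\vol(V)$ tends to infinity with $\deg C$. So no bound of the form $o(\vol V)$ holds, even in the fixed variety $S_1\times S_2$.

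\end{document}
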